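\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\begin{document}
\title{The distance between two non-hyperbolic handlebody attachments is less than 2000}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a boundary component of genus $g\geq2$ of a simple 3-manifold. Attach a handlebody or a compression body along $F$ in two ways. We prove that if neither resulting manifold is hyperbolic, then the two attachments have meridians which meet fewer than 2000 times. The bound depends neither on the manifold nor on $g$. It follows that for $g\geq1000$ the two sets of meridians are at distance at most 2 in the curve complex, and this is best possible.
\end{abstract}

\section{Introduction}

All 3-manifolds in this paper are compact and orientable. One with nonempty boundary is \emph{simple} if it is not a ball and contains no essential sphere, disk, annulus or torus. A 3-manifold is \emph{hyperbolic} if, after its boundary tori are removed, it has a complete hyperbolic metric of finite volume with totally geodesic boundary. Simple manifolds are hyperbolic by Thurston's theorem.

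Let $M$ be simple and let $F$ be a component of $\partial M$. Write $\Delta(\alpha,\beta)$ for the geometric intersection number of two slopes on $F$, that is, of two isotopy classes of essential simple closed curves. Let $C$ be a compression body with $\partial_+C=F$ and no spheres in $\partial_-C$; handlebodies are allowed. Put $M(C)=M\cup_FC$. A \emph{meridian} of $C$ is a slope on $F$ which bounds a disk in $C$. Dehn filling and 2-handle addition are special cases of this construction.

The basic question is how far apart two attachments can be when both destroy hyperbolicity. The following is known.

(1) If $\partial M$ is a torus, two non-hyperbolic Dehn fillings have $\Delta\leq8$. This was conjectured by Gordon and proved by Lackenby and Meyerhoff [LM].

(2) Suppose $F$ has genus $g\geq2$ and a single 2-handle is added along a separating slope. Scharlemann and Wu [SW] showed that only finitely many such slopes give non-simple manifolds, and that their distances are bounded by an absolute constant. For two reducible additions, Zhang, Qiu and Li [ZQL] proved $\Delta\leq4$. This was lowered to 2 by Qiu and Zhang [QZ] and to 0 by Guo [G]. For two $\partial$-reducible additions, Lou and Zhang [LZ] proved $\Delta\leq8$. These arguments need embedded essential surfaces, so they do not apply when a handlebody is attached and the result is $S^3$, a lens space or a small Seifert fibered space.

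(3) For handlebodies, Lackenby [La] found a finite set of curves which contains a meridian of every exceptional attachment. These curves are the simple geodesics below a length which grows linearly with $g$. The collar lemma then bounds their intersection numbers by an exponential function of $g$.

We show that the genus plays no role. As in (1), there is one bound for all non-hyperbolic attachments.

\medskip
{\bf Theorem 1.} \ {\it Let $M$ be a simple 3-manifold and $F$ a component of $\partial M$ of genus at least two. Let $C_1$ and $C_2$ be handlebodies or compression bodies attached along $F$. If neither $M(C_1)$ nor $M(C_2)$ is hyperbolic, then $C_1$ has a meridian $\alpha_1$ and $C_2$ has a meridian $\alpha_2$ such that $\Delta(\alpha_1,\alpha_2)<2000$.}

\medskip
Let $d(C_1,C_2)$ be the least distance in the curve complex of $F$ between a meridian of $C_1$ and a meridian of $C_2$.

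\medskip
{\bf Theorem 2.} \ {\it Under the hypotheses of Theorem 1, if $F$ has genus at least $1000$, then $d(C_1,C_2)\leq2$. In every such genus there are examples with $d(C_1,C_2)=2$.}

\medskip
{\bf Comments on Theorems 1 and 2.}

{\bf 1.} \ The proofs give a little more. The hypothesis on $M(C_i)$ may be replaced by the hypothesis that $\pi_1(C_i)\to\pi_1(M(C_i))$ is not injective. Also, in genus at least 1000, there is a slope $\gamma$ such that $M(C)$ is hyperbolic whenever all meridians of $C$ are at curve complex distance at least 3 from $\gamma$. This parallels Hempel's criterion of distance at least 3 for Heegaard splittings [H].

{\bf 2.} \ One cannot ask for a bound on all pairs of meridians. The comments in [ZQL] point out that non-separating reducing slopes can be arbitrarily far apart. If $C$ is obtained from one non-separating 2-handle, then the boundary of any once-punctured torus containing the attaching curve is also a meridian, and Theorem 1 may select it.

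{\bf 3.} \ We do not claim that 2000 is sharp. For single separating 2-handles the bounds in (2) are much better. We do not settle the conjecture of [QZ] that two separating $\partial$-reducing slopes are disjoint.

{\bf 4.} \ The outline of Section 3, with minimal punctured surfaces and an area estimate, is that of [La] and of Hass, Wang and Zhou [HWZ]. Those papers use a collar of $F$ of constant width, and the width shrinks as $g$ grows. We let the width vary from point to point. This defines a weighted length on $F$, in which every non-hyperbolic attachment has a meridian shorter than $6.3$. Two curves of this length can be compared without reference to $g$.

\section{Weighted length}

Give $M$ its hyperbolic metric. The universal cover is a convex subset of $\mathbb H^3$, bounded by a locally finite family of planes at positive distance from one another. We call them \emph{boundary planes}. The distance between two points is written $|xy|$.

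Fix a boundary plane $\Pi$. For another boundary plane $U$, let $d_U$ be its distance from $\Pi$, and let $o_U\in\Pi$ be the foot of the common perpendicular. For $x\in\Pi$ put
$$\sigma_U(x)=\sinh \operatorname{dist}(x,U)=\sinh d_U\,\cosh|xo_U|.$$
Let $\delta(x)$ be the distance from $x$ to the union of the boundary planes other than $\Pi$, and put
$$\sigma=\sinh\delta=\min_U\sigma_U,\qquad \rho=\sinh(\delta/2).$$
These functions descend to the geodesic boundary of $M$. The \emph{weighted length} of a path $\gamma$ there is
$$L(\gamma)=\int_\gamma\rho\,ds.$$
The word ``length'' alone refers to the hyperbolic metric. A slope on $F$ is \emph{short} if it has a simple representative with $L<6.3$.

The first lemma expresses the disjointness of boundary planes, as in Basmajian [Ba].

\medskip
{\bf Lemma 2.1.} \ {\it If $\Pi$, $U$ and $V$ are distinct boundary planes, then}
$$\sinh d_U\,\sinh d_V\,\cosh|o_Uo_V|\geq\cosh d_U\,\cosh d_V+1.$$

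{\bf Proof.} \ None of the three planes separates the other two. Hence their common perpendiculars are alternate sides of a planar right-angled hexagon. The cosine rule for this hexagon gives
$$\cosh\operatorname{dist}(U,V)=\sinh d_U\,\sinh d_V\,\cosh|o_Uo_V|-\cosh d_U\,\cosh d_V,$$
and the left side is at least 1. \hfill$\Box$

\medskip
Part (3) of the next lemma plays the role that Shimizu's lemma plays for a cusp.

\medskip
{\bf Lemma 2.2.} \ {\it (1) The function $\log\sigma$ is 1-Lipschitz on $F$.

(2) Every homotopically nontrivial loop in $F$ contains a point where $\sigma\geq1$.

(3) If such a loop has length $\ell$ and passes through $x$, then $\sinh(\ell/2)\geq1/(2\sigma(x))$.}

\medskip
{\bf Proof.} \ (1) Each $\log\sigma_U$ is 1-Lipschitz, because $\log\cosh$ is.

For the other parts, lift the loop to a path in a boundary plane $\Pi$ from $x$ to $\phi x$, where $1\neq\phi\in\pi_1(F)$. For every boundary plane $U\neq\Pi$ we have $\phi U\neq U$, since otherwise $\phi$ would fix $o_U$.

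(2) We have $2\cosh s\cosh t\geq\cosh(s+t)$. So for $U\neq V$ and any $y\in\Pi$, the triangle inequality and Lemma 2.1 give
$$2\sigma_U(y)\sigma_V(y)\geq\sinh d_U\,\sinh d_V\,\cosh|o_Uo_V|\geq2.$$
Thus the open sets $\{\sigma_U<1\}$ are pairwise disjoint. If $\sigma<1$ along the lifted path, then the path stays in one of these sets, and so $\phi U=U$ for some $U$. This is impossible.

(3) Choose $U$ with $\sigma_U(x)=\sigma(x)$, and put $s=|xo_U|$. Lemma 2.1 with $V=\phi U$ gives
$$\sinh\bigl(|o_U\,\phi o_U|/2\bigr)\geq1/\sinh d_U.$$
The function $y\mapsto\sinh(|y\,\phi y|/2)$ is a constant multiple of the hyperbolic cosine of the distance from $y$ to the axis of $\phi$. Its logarithm is therefore 1-Lipschitz. Hence
$$\sinh(\ell/2)\geq\sinh\bigl(|x\,\phi x|/2\bigr)\geq\frac{e^{-s}}{\sinh d_U}\geq\frac1{2\sigma(x)}.$$
\hfill$\Box$

\medskip
We can write $\rho=\sigma\,h(\sigma)$, where
$$h(t)=\bigl(2+2\sqrt{1+t^2}\,\bigr)^{-1/2}.$$
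The function $h$ is decreasing, $h\leq1/2$, and $t\,h(t)$ is increasing. Let $G(t)=\int_0^th$. The substitution $S=t\,h(t)$ turns $h\,dt$ into $\bigl(2-(1+S^2)^{-1}\bigr)\,dS$, so
$$G(t)=2S-\arctan S,\qquad S=t\,h(t).$$

{\bf Lemma 2.3.} \ {\it If a loop $\gamma$ in $F$ has length at least $2a$ and contains a point where $\sigma\geq t$, then $L(\gamma)\geq2\bigl(G(t)-G(te^{-a})\bigr)$.}

\medskip
{\bf Proof.} \ Travel a distance $u\leq a$ from that point along $\gamma$, in either direction. By Lemma 2.2(1), $\sigma\geq te^{-u}$ there. Hence
$$L(\gamma)\geq2\int_0^a te^{-u}\,h(te^{-u})\,du=2\int_{te^{-a}}^th.$$
\hfill$\Box$

\medskip
{\bf Lemma 2.4.} \ {\it (1) If a loop $\gamma$ has length at least $8$ and $L(\gamma)<6.3$, then $\sigma<10.7$ everywhere on $\gamma$.

(2) If a homotopically nontrivial loop $\gamma$ contains a point where $\sigma\leq10.7$, then $L(\gamma)>0.2$.}

\medskip
{\bf Proof.} \ (1) For $t=10.7$ we have $S=2.2075\ldots$ and $G(t)>3.269$. Also $G(te^{-4})\leq te^{-4}/2<0.098$. If $\sigma\geq10.7$ somewhere on $\gamma$, then Lemma 2.3 gives $L(\gamma)>6.34$.

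(2) By Lemma 2.2(2) and continuity, $\gamma$ contains a point where $\sigma$ takes a value $t\in[1,10.7]$. Define $a$ by $\sinh a=1/(2t)$. By Lemma 2.2(3), $\gamma$ has length at least $2a$. Put
$$D(t)=t-te^{-a}=t+\tfrac12-\sqrt{t^2+\tfrac14}.$$
This is an increasing function of $t$. Lemma 2.3 gives $L(\gamma)\geq2h(t)D(t)$, and we estimate this on three intervals:
$$\begin{array}{ll}
1\leq t\leq4:&2h(4)D(1)>2(0.3124)(0.3819)>0.2,\\[2pt]
4\leq t\leq9:&2h(9)D(4)>2(0.2229)(0.4688)>0.2,\\[2pt]
9\leq t\leq10.7:&2h(10.7)D(9)>2(0.2063)(0.4861)>0.2.
\end{array}$$
\hfill$\Box$

\section{Short meridians}

In this section we show that every non-hyperbolic attachment has a short meridian. We use two standard consequences of the hyperbolic structure on $M$.

\begin{itemize}
\item Every subgroup $\mathbb Z^2$ of $\pi_1(M)$ comes from a boundary torus.
\item If an annulus is mapped into $M$, with its boundary in $\partial M$ and its core homotopically nontrivial, then its spanning arc is homotopic into $\partial M$.
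\end{itemize}

Homotopies of arcs always fix the endpoints.

\medskip
{\bf Lemma 3.1.} \ {\it Let $P$ be a compact, connected, orientable surface with $\partial P\neq\emptyset$ and $\chi(P)<0$. Let $f\colon(P,\partial P)\to(M,\partial M)$ send no essential simple arc to a path homotopic into $\partial M$. Then $f$ is homotopic, as a map of pairs, to a map for which the components of $\partial P$ sent to $F$ have total weighted length at most $2\pi|\chi(P)|$.}

\medskip
{\bf Proof.} \ We straighten $f$ in Thurston's manner. Remove the components of $\partial P$ which are sent to tori, and call the result $P^*$. Cut $P$ into hexagons along disjoint essential arcs. A lift of a hexagon to the universal cover determines three boundary planes or parabolic points, and by hypothesis these are distinct. They span a totally geodesic right-angled hexagon perpendicular to the planes, with an ideal vertex in place of a side for each parabolic point. Homotope $f$ to send each hexagon to the corresponding geodesic one.

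The induced metric on $P^*$ is hyperbolic with geodesic boundary. It is complete, because equivariant horoballs cut out closed horocycles around the punctures. Its area is $2\pi|\chi(P)|$. The map $f$ is now 1-Lipschitz and preserves arclength along $\partial P^*$.

For $x\in\partial P^*$, let $w(x)$ be the distance along the inward normal from $x$ to the cut locus of $\partial P^*$. These normal segments have disjoint interiors, so
$$\int_{\partial P^*}\sinh w(x)\,dx\leq2\pi|\chi(P)|.$$
If $w(x)<\infty$, then the far end of the segment has a second shortest path to $\partial P^*$. The two paths form an essential simple arc of length $2w(x)$ starting at $x$. Its image lifts to a path between two different boundary planes. Hence $\delta(f(x))\leq2w(x)$, which means that $\rho(f(x))\leq\sinh w(x)$. Integrating gives the lemma. \hfill$\Box$

\medskip
Fix a compression body $C$, and put
$$N=M(C),\qquad B=C\cup\partial M,\qquad K=\ker\bigl(\pi_1(F)\to\pi_1(C)\bigr).$$
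Each component of $B$ is aspherical. Consider maps $f\colon\hat P\to N$ with $f(\partial\hat P)\subset B$, where $\hat P$ is a disk, an annulus or a torus. We call $f$ \emph{essential} in the following cases.

\begin{itemize}
\item $\hat P$ is a disk, and $f$ is not homotopic rel boundary into $B$.
\item $\hat P$ is an annulus whose core is nontrivial in $N$, and whose spanning arc is not homotopic into $B$.
\item $\hat P$ is a torus, $f_*$ is injective, and its image is not conjugate into the image of the fundamental group of a component of $B$.
\end{itemize}

{\bf Lemma 3.2.} \ {\it Suppose that every loop in $F$ representing a nontrivial element of $K$ has $L>2\pi$. Then there are no essential maps.}

\medskip
{\bf Proof.} \ We treat disks first, then annuli, then tori. Suppose that an essential map $f$ of the type under consideration exists.

Homotope $f(\partial\hat P)$ within $B$ into $\partial M$, and make $f$ transverse to the cocores of the handles of $C$. After a further homotopy, there are disjoint disks $D_1,\ldots,D_p$ in the interior of $\hat P$ with $f(D_i)\subset C$, such that $P=\hat P-\bigcup\operatorname{int}D_i$ satisfies $f(P,\partial P)\subset(M,\partial M)$. Among all essential maps of this type and of this form, choose one with $p$ least.

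Since $M$ is aspherical and $\partial$-irreducible, the two facts recalled above show that $p\geq1$. Each $f(\partial D_i)$ represents an element of $K$. This element is nontrivial, since otherwise we could homotope $f|D_i$ into $F$ and reduce $p$.

\medskip
{\bf Claim.} \ No essential simple arc $a$ of $P$ is sent to a path homotopic into $\partial M$.

\medskip
{\bf Proof.} \ Otherwise, homotope $f$ so that a neighborhood of $a$ in $P$ is sent into $\partial M$. Let $E$ be the union of this neighborhood with those $D_i$ which it meets. Then $f(E)\subset B$. There are four cases.

{\bf Case 1.} \ {\it The arc joins two different components of $\partial P$.}

If it joins $\partial D_i$ to $\partial D_j$, replace $D_i$ and $D_j$ by the disk $E$. If it joins $\partial D_i$ to $\partial\hat P$, delete $E$ from $\hat P$. Either move reduces $p$. Otherwise $\hat P$ is an annulus and $a$ is a spanning arc, which contradicts essentiality.

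{\bf Case 2.} \ {\it Both ends lie on one component of $\partial\hat P$.}

Suppose $\hat P$ is a disk. Then $a$ divides it into two disks, each containing fewer than $p$ of the $D_i$. Both are inessential by minimality, so $f$ is inessential.

Suppose $\hat P$ is an annulus. Then $a$ cuts off a disk which contains some $D_i$. Deleting this disk leaves an essential annulus with smaller $p$.

{\bf Case 3.} \ {\it Both ends lie on $\partial D_i$, and the core of the annulus $E$ is inessential in $\hat P$.}

One boundary component of $E$ bounds a disk $D'$ whose interior misses $E$. Since $a$ is essential in $P$, the disk $D'$ contains at least one of the $D_j$, and it contains at most $p-1$ of them. The map $f|D'$ is inessential, either by minimality or because disks have already been treated. Homotope it into $B$. The disk $E\cup D'$ then replaces $D_i$ and the $D_j$ inside it, and this reduces $p$.

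{\bf Case 4.} \ {\it Both ends lie on $\partial D_i$, and the core of $E$ is essential in $\hat P$.}

The complement of $E$ consists of two annuli if $\hat P$ is an annulus, and of one annulus if $\hat P$ is a torus. Their cores are nontrivial in $N$. These annuli are inessential, either by minimality or because annuli have already been treated. So their spanning arcs are homotopic into $B$.

If $\hat P$ is an annulus, it follows that its own spanning arc is homotopic into $B$. If $\hat P$ is a torus, then two generators of $\pi_1(\hat P)$, based in $E$, are homotopic into $B$. Both conclusions contradict essentiality. \hfill$\Box$(Claim)

\medskip
If $\hat P$ is a disk and $p=1$, then $P$ is an annulus with nontrivial core in $M$. Its spanning arc is homotopic into $\partial M$, contrary to the Claim. In every other case $\chi(P)=\chi(\hat P)-p<0$, and Lemma 3.1 applies. After the homotopy given there, the loops $f(\partial D_i)$ still represent nontrivial elements of $K$. Therefore
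$$2\pi p<\sum_{i=1}^pL\bigl(f(\partial D_i)\bigr)\leq2\pi\bigl(p-\chi(\hat P)\bigr)\leq2\pi p,$$
which is absurd. \hfill$\Box$

\medskip
The next lemma is the shortest-curve argument from Maskit's planarity theorem [Ma].

\medskip
{\bf Lemma 3.3.} \ {\it If some loop with $L\leq2\pi$ represents a nontrivial element of $K$, then $C$ has a short meridian.}

\medskip
{\bf Proof.} \ Choose a smooth metric on $F$ whose lengths are within a factor $1.001$ of weighted lengths. In this proof, ``length'' refers to that metric. Let $\gamma$ be a shortest loop representing a nontrivial element of $K$. It is a closed geodesic, and
$$L(\gamma)\leq(1.001)^2\,2\pi<6.3.$$
Since $\pi_1(C)$ is torsion free, $\gamma$ is not a multiple of a shorter geodesic. So its self-intersections are transverse.

Let $F'$ be the cover of $F$ with fundamental group $K$. The lifts of $\gamma$ are shortest essential loops in $F'$. A lift cannot cross itself, for it would then split into two shorter loops, one of them essential.

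Suppose two different lifts cross. The surface $F'$ lies in the boundary of the universal cover of $C$, so it is planar, and the lifts cross at least twice. Fix two crossing points. Let $a_1$ and $a_2$ be the shorter arcs between them on the two lifts, numbered so that $a_2$ is no longer than $a_1$. The loop $a_1\cup a_2$ has a corner and is no longer than $\gamma$, so it is inessential. Now replace $a_1$ by $a_2$ in the first lift. This gives an essential loop which has a corner and is no longer than $\gamma$. It can be shortened, a contradiction.

Thus $\gamma$ is simple. By Dehn's lemma it is a meridian. \hfill$\Box$

\medskip
{\bf Proposition 3.4.} \ {\it If $C$ has no short meridian, then $M(C)$ is hyperbolic and $\pi_1(C)\to\pi_1(M(C))$ is injective.}

\medskip
{\bf Proof.} \ By Lemmas 3.2 and 3.3, there are no essential maps.

The case of disks says that $\pi_2(N,B_0)=0$ for every component $B_0$ of $B$. Hence $\pi_1(B_0)$ injects into $\pi_1(N)$, and $\pi_2(N)=0$. So $\pi_1(N)$ is infinite, and $N$ is irreducible by the Poincar\'e conjecture. Each component of $\partial N$ is $\pi_1$-injective in $B$, so $\partial N$ is incompressible.

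Recall that $\pi_1(C)$ is the free product of a free group and the fundamental groups of the components of $\partial_-C$. By the case of tori, every subgroup $\mathbb Z^2$ of $\pi_1(N)$ is conjugate into some $\pi_1(B_0)$. It therefore comes from a torus of $\partial N$.

Let $A$ be an incompressible annulus properly embedded in $N$. By the case of annuli, its spanning arc is homotopic to a path $u$ in a component $B_0$ of $B$. The path $u$ conjugates one boundary curve of $A$ to the other in $N$, and hence already in $B_0$. In a free product, each factor is malnormal, and nontrivial elements of different factors are not conjugate. So if $B_0=C$, then $u$ is homotopic into $\partial_-C$. If $B_0\neq C$, then $B_0\subset\partial N$. In both cases the spanning arc is homotopic into $\partial N$, so $A$ is $\partial$-parallel.

If $\partial N\neq\emptyset$, then $N$ is simple, and so it is hyperbolic. If $N$ is closed, then it is irreducible, and its fundamental group is infinite and contains no $\mathbb Z^2$. It is hyperbolic by Perelman's geometrization theorem. \hfill$\Box$

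\section{Intersections of short slopes}

{\bf Proposition 4.1.} \ {\it If $\alpha$ and $\beta$ are short slopes on $F$, then $\Delta(\alpha,\beta)\leq1984$.}

\medskip
{\bf Proof.} \ There are two cases.

{\bf Case 1.} \ {\it The geodesics representing $\alpha$ and $\beta$ both have length at most $8$.}

By the collar lemma [Bu], $\alpha$ has an embedded collar whose width on each side is at least $\operatorname{arcsinh}(1/\sinh4)>0.0366$. The geodesic $\beta$ crosses this collar once for each intersection point. So $\Delta(\alpha,\beta)\leq8/0.0732<110$.

{\bf Case 2.} \ {\it One of the geodesics, say $\alpha$, has length greater than $8$.}

Choose transverse simple representatives $a$ and $b$ of $\alpha$ and $\beta$, each with $L<6.3$. If they form a bigon, take an innermost one. Replace its side of greater weighted length by a parallel copy of the other side, lying just outside the bigon. This removes two intersection points, and it increases weighted length by as little as we wish. So we may assume that $|a\cap b|=\Delta(\alpha,\beta)>0$. Then a lift of $a$ and a lift of $b$ to the universal cover of $F$ meet at most once.

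The curve $a$ has length greater than 8. By Lemma 2.4(1), $\sigma<10.7$ at every point of $a\cap b$. By Lemma 2.4(2), every nontrivial loop through such a point has $L>0.2$. In particular $L(a)>0.2$ and $L(b)>0.2$.

Parametrize $a$ and $b$ by weighted length. Each point of $a\cap b$ gives a point of the torus
$$T=\bigl(\mathbb R/L(a)\mathbb Z\bigr)\times\bigl(\mathbb R/L(b)\mathbb Z\bigr).$$
Give $T$ the $\ell^1$ metric. Let $z$ and $z'$ be different points of $a\cap b$. Their distance in $T$ is the weighted length of a loop made of an arc of $a$ and an arc of $b$, each joining $z$ to $z'$. This loop is nontrivial, since otherwise a lift of $a$ and a lift of $b$ would meet twice. So the distance is greater than $0.2$.

The balls of radius $0.1$ about the points of $a\cap b$ are therefore embedded in $T$ and pairwise disjoint. Each has area $0.02$. Hence
$$\Delta(\alpha,\beta)\leq\frac{L(a)L(b)}{0.02}<\frac{(6.3)^2}{0.02}=1984.5.$$
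\hfill$\Box$

\section{An example}

We use two results of Myers [My].

\begin{itemize}
\item Every connected 3-manifold without spherical boundary components contains a knot with simple exterior. Combined with Thurston's Dehn filling theorem, this shows that any finite nonempty union of closed orientable surfaces of genus at least two is the boundary of a connected simple manifold.
\item Suppose simple manifolds are glued along subsurfaces of their boundaries. Assume that these subsurfaces and their complements are incompressible, and that every component of the subsurfaces has negative Euler characteristic. Then the result is simple [My, Lemma 2.1].
\end{itemize}

{\bf Proposition 5.1.} \ {\it For every $g\geq8$ there is a simple manifold $M$, with connected boundary $F$ of genus $g$, and there are separating slopes $\alpha,\beta$ on $F$ with $\Delta(\alpha,\beta)>0$, such that adding a 2-handle along either slope gives a non-hyperbolic manifold.}

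\medskip
{\bf Proof.} \ Write a once-punctured torus $P$ as the union of two disjoint hexagons $h_1,h_2$ and a set $P_0$ of three bands joining them. Inside $P\times[0,3]$ put
$$H=\bigl(P_0\times[0,3]\bigr)\cup\bigl((h_1\cup h_2)\times([0,1]\cup[2,3])\bigr).$$
Thus $H$ is $P\times[0,3]$ with one horizontal slot removed from each $h_i\times[0,3]$. The surface $\Sigma=H\cap(\partial P\times[0,3])$ is an annulus with six holes, three for each slot. The rest of $\partial H$ is a surface $R$ consisting of $P\times0$, $P\times3$ and two pairs of pants.

Cap each of the eight boundary circles of $\Sigma$ with a one-holed surface of positive genus, so that the resulting closed surface $F$ has genus $g$. The same caps close up $R$ to four surfaces of genus at least two. Let $Y$ be a connected simple manifold bounded by these four surfaces, and put $M=H\cup_RY$. Then $\partial M=F$.

\medskip
{\bf Claim.} \ $M$ is simple.

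\medskip
{\bf Proof.} \ The double of $M$ is $DH\cup DY$, where $H$ is doubled along $\Sigma$ and $Y$ is doubled along the caps. By Myers's gluing lemma, $DY$ is simple.

The manifold $DH$ consists of three solid tori and four thickened pairs of pants, glued along longitudinal annuli. It is irreducible. It deformation retracts to four pairs of pants which share their three boundary circles. Give these pants the same hyperbolic metric with geodesic boundary. The resulting complex is compact and locally CAT$(-1)$, so $\pi_1(DH)$ contains no $\mathbb Z^2$. Each component of $\partial DH$ retracts homeomorphically onto the union of two of the pants, which is locally convex. So $\partial DH$ is incompressible.

It follows that the double of $M$ is irreducible. Since $DY$ has no essential annuli, an incompressible torus in the double could be isotoped into $DH$ or into $DY$. Neither contains one. An essential sphere, disk, annulus or torus in $M$ would give an essential sphere or torus in the double. Hence $M$ is simple. \hfill$\Box$(Claim)

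\medskip
Join $h_1\times\frac12$ to $h_2\times\frac52$ through $P_0\times[0,3]$. This gives a copy of $P$ properly embedded in $M$; let $\alpha$ be its boundary. Define $\beta$ in the same way, using $h_1\times\frac52$ and $h_2\times\frac12$. Both curves lie in the planar surface $\Sigma$, so both separate $F$.

Divide the caps into four groups: the bottom cap, the top cap, the caps of the first slot, and the caps of the second slot. Each side of $\alpha$ shares one of these groups with each side of $\beta$. So the first homology of each side of $\alpha$ meets that of each side of $\beta$ nontrivially in $H_1(F)$. This cannot happen for disjoint separating curves. Hence $\Delta(\alpha,\beta)>0$.

A vertical arc in $P_0\times[0,3]$ closes up through $Y$ to a loop which meets each copy of $P$ once. So adding a 2-handle along $\alpha$, or along $\beta$, produces a non-separating torus. A hyperbolic manifold contains no such torus. \hfill$\Box$

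\section{Proofs of Theorems 1 and 2}

{\bf The proof of Theorem 1.} \ By Proposition 3.4, each $C_i$ has a short meridian $\alpha_i$. By Proposition 4.1, $\Delta(\alpha_1,\alpha_2)\leq1984$. \hfill$\Box$(Theorem 1)

\medskip
{\bf The proof of Theorem 2.} \ If two curves in minimal position fill a closed surface of genus $g$, then an Euler characteristic count shows that they meet at least $2g-1$ times. For $g\geq1000$, Proposition 4.1 therefore shows that no two short slopes fill $F$. So any two short slopes are disjoint from a common essential curve, and their distance in the curve complex is at most 2. Applying this to the short meridians of $C_1$ and $C_2$ gives $d(C_1,C_2)\leq2$.

Now take $M$, $\alpha$ and $\beta$ from Proposition 5.1. Let $C_1$ and $C_2$ be obtained from $F\times I$ by adding a 2-handle along $\alpha$ and along $\beta$ respectively. Since these slopes separate, $\alpha$ is the only meridian of $C_1$ and $\beta$ is the only meridian of $C_2$. They intersect, so $d(C_1,C_2)=2$. \hfill$\Box$(Theorem 2)

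\medskip
The two assertions of Comment 1 follow in the same way from Propositions 3.4 and 4.1. For the second, take $\gamma$ to be any short slope. If there is none, then every $M(C)$ is hyperbolic and any slope will do.

\end{document}
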